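\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Orth}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\diag}{diag}

\title{Congruence Testing of Point Sets by Pruning Frames}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We give a short proof of the theorem of Kim and Rote that congruence of two
$n$-point sets in 4-space can be decided in $O(n\log n)$ time. With an
additional argument, the method extends to every fixed dimension.
\end{abstract}

\tableofcontents

\section{Problem Statement}

Two sets $A,B\subset\R^d$ of $n$ points each are \emph{congruent} if $B=gA+t$
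for some orthogonal matrix $g$ and some vector $t$. They are \emph{directly
congruent} if $g$ can be taken to be a rotation, i.\,e., $\det g=1$. Kim and
Rote~\cite{KR} showed that for $d=4$, both properties can be tested
deterministically in $O(n\log n)$ time and $O(n)$ space. We reprove their
theorem with a much simpler algorithm.

\paragraph{Problem Set-Up.}
A congruence takes centroid to centroid. We therefore put both centroids at the
origin and ask only whether $gA=B$. If exactly one of the sets contains the
origin, the answer is no. If both do, we remove it. So we assume that $A$ and
$B$ are nonempty sets of nonzero vectors. An algorithm for rotations suffices,
since a second run on a mirror image of $A$ covers the other orthogonal matrices.

\section{The Computational Model}

As in \cite{KR}, we work on the Real-RAM. We need only comparisons, the four
arithmetic operations, and square roots. The dimension is a constant.

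We regard a $d\times d$ matrix $M$ as a point of $\R^{d^2}$ with the Euclidean
norm $\|M\|$. Then $\|gMh\|=\|M\|$ for orthogonal $g$ and $h$. Sets of vectors
or matrices are stored without repetitions in balanced search trees, in
lexicographic order. Searching, inserting and deleting take logarithmic time.

\section{Overview}

Section~\ref{sec:previous} reviews earlier algorithms and names the ideas that
we borrow. Sections~\ref{sec:packing}--\ref{sec:generators} provide three
elementary lemmas. Sections~\ref{sec:flow}--\ref{sec:frames} contain the
algorithm for 4-space and its analysis. The only geometric algorithm that we use
as a black box is the computation of closest pairs. In particular, we do not call
a congruence test for two or three dimensions.

Section~\ref{sec:higher} extends the result to all fixed dimensions. The proof
for 4-space does not depend on that section.

\section{Previous Algorithms}
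\label{sec:previous}

\subsection{Two and Three Dimensions}

Time $O(n\log n)$ was achieved in the plane by Manacher~\cite{Man}, and in
3-space by Atkinson~\cite{Atk} and by Alt, Mehlhorn, Wagener, and
Welzl~\cite{Alt}. This is optimal~\cite{Atk}. Atkinson's algorithm already uses
closest pairs and a form of \emph{pruning}: split a set by a criterion that
congruences respect, and continue with the smallest class.

\subsection{Four and Higher Dimensions}

\paragraph{Akutsu (1998)~\cite{Aku}; Brass and Knauer (2002)~\cite{BK}.}
These algorithms guess the images of a few points and recurse in the orthogonal
complement. Akutsu's algorithm is randomized. He reports an idea of
Matou\v{s}ek: since there are only $O(n)$ closest pairs, two points can be
guessed for the price of one. Brass and Knauer extend this to triples and obtain
deterministic time $O(n^{\lceil d/3\rceil}\log n)$. Point sets in orthogonal
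planes are an exceptional case for them, as they will be for us.

\paragraph{Kim and Rote (2016)~\cite{KR}.}
To our knowledge, this is the only earlier $O(n\log n)$ algorithm for 4-space;
see \cite{CCTW} for a recent summary of the literature. It prunes the
closest-pair graph until the graph is very regular. The graph then has mirror
symmetries, which are handled by the classification of reflection groups, or it
contains helical cycles. Both cases lead to great circles. These are condensed
with the help of closest pairs in Pl\"ucker space and, for isoclinic circles,
Hopf fibrations. The algorithm ends with a three-dimensional congruence test or
with a procedure based on Voronoi diagrams on a torus.

We adopt three ideas from this work: taking closest pairs of \emph{planes},
splitting 4-space into $2+2$ dimensions when few planes remain, and pruning until
the symmetries act transitively on what is left. The difference is that we prune
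orthonormal bases instead of points. No rotation other than the identity fixes a
basis, so there are no types of local symmetry to distinguish. We also keep a
basis with each plane, and so isoclinic planes need no special care.

\paragraph{Other Sources.}
The distance between subspaces in Section~\ref{sec:subspaces} is, up to scaling,
the chordal distance of Conway, Hardin, and Sloane~\cite{CHS}, which \cite{KR}
discusses as an alternative. Section~\ref{sec:generators} adapts Gromov's
short-basis argument~\cite{Gro}. Equivariant sets of frames are also used in
machine learning~\cite{Puny}. The orbit and stabilizer computations are standard
in computational group theory~\cite{Ser}.

\section{Packing and Closest-Pair Graphs}
\label{sec:packing}

\begin{lemma}\label{lem:packing}
Let $p\in\R^N$ and $Z\subset\R^N\setminus\{p\}$. If
$\|z-z'\|\ge\max\{\|z-p\|,\|z'-p\|\}$ for all distinct $z,z'\in Z$, then
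$|Z|\le3^N$.
\end{lemma}

\begin{proof}
The side $zz'$ is a longest side of the triangle $pzz'$, so the angle at $p$ is
at least $60^\circ$. The unit vectors $(z-p)/\|z-p\|$ therefore have pairwise
distance at least $1$. The open balls of radius $1/2$ around them are disjoint
and lie in a ball of radius $3/2$. Compare volumes.
\end{proof}

The \emph{closest-pair graph} of a finite set in $\R^N$ joins two points if their
distance is the smallest one between distinct points of the set. It has an edge
whenever there are at least two points. By Lemma~\ref{lem:packing}, its degrees
are at most $3^N$. We use the following classical result of Bentley and
Shamos~\cite{BS}: for fixed $N$, the closest-pair graph of $m$ points in $\R^N$
can be computed in $O(m\log m)$ time and $O(m)$ space.\footnote{Any algorithm for
the minimum distance $\delta$ will do. To list all edges, sort the points by each
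coordinate and cut the list into groups, starting a new group at the first value
that exceeds the start of the current group by more than $\delta$. Only $O(1)$
points share all $N$ group numbers, and each group number changes by at most $1$
along an edge.}

\section{Distances between Subspaces}
\label{sec:subspaces}

We identify a linear subspace $P\subseteq\R^d$ with the matrix of the orthogonal
projection onto it. Thus subspaces are points of $\R^{d^2}$, and
$\|P\|=\sqrt{\dim P}$. An orthogonal map $g$ turns the matrix $P$ into
$gPg^{-1}$, so it preserves distances between subspaces.

For $e\in P$ and a second subspace $Q$, the vector $(I-P)Qe$ is orthogonal to
$P$. We will use such vectors to extend a basis of $P$. This can fail only if $Q$
is far from $P$.

\begin{lemma}\label{lem:subspaces}
Let $P\ne Q$ be subspaces of dimension $k$, and let $e_1,\dots,e_k$ be a basis of
$P$. If $(I-P)Qe_j=0$ for all $j$, then $\|P-Q\|\ge\sqrt2$.
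\end{lemma}

\begin{proof}
The hypothesis says that $QP=PQP$. The right-hand side is symmetric, so $QP=PQ$.
Hence $P$ and $Q$ are diagonal $0$-$1$ matrices in a common orthonormal basis.
They are different and have the same number of ones, so they differ in at least
two entries.
\end{proof}

\section{Small Generating Sets}
\label{sec:generators}

The next lemma lets us recognize a finite group of orthogonal matrices by a
constant number of tests. We write $\gen S$ for the group generated by $S$.

\begin{lemma}\label{lem:generators}
Let $H\subset\Orth(d)$ be a set of $m$ matrices with $I\in H$. In $O(m\log m)$
time, one can find a subset $S\subseteq H$ with $|S|\le3^{d^2}$ and the following
property: if $Hs=H$ for all $s\in S$, then $H=\gen S$.
\end{lemma}

\begin{proof}
Scan the matrices $h\in H\setminus\{I\}$ in order of increasing distance from
$I$. Put $h$ into $S$ unless some $s$ that is already in $S$ satisfies
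\begin{equation}\label{eq:closer}
  \|h-s\|<\|h-I\|.
\end{equation}
If $h$ enters $S$ after $s$, then $\|h-s\|\ge\|h-I\|\ge\|s-I\|$. So
Lemma~\ref{lem:packing} with $p=I$ bounds $|S|$, and the scan takes linear time
after sorting. In the end, every $h\in H\setminus\{I\}$ satisfies
\eqref{eq:closer} for some $s\in S$, possibly $s=h$.

Suppose that $Hs=H$ for all $s\in S$. Then $\gen S\subseteq H$, because $I\in H$.
If $H\setminus\gen S$ is nonempty, let $h$ be an element of it that is closest to
$I$, and take $s$ as in \eqref{eq:closer}. Then $hs^{-1}$ also lies in
$H\setminus\gen S$, and $\|hs^{-1}-I\|=\|h-s\|<\|h-I\|$, a contradiction.
\end{proof}

\section{Overview of the New Algorithm}
\label{sec:flow}

\paragraph{Preliminaries.}
Let $G$ be a subgroup of $\Orth(d)$. A \emph{solution} is an element $g\in G$
with $gA=B$. A \emph{frame} is a matrix $x\in G$, viewed as the orthonormal basis
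formed by its columns. Thus $xv$ is the point that has coordinates $v$ in the
frame $x$. Two sets of frames $X,Y\subseteq G$ are \emph{matching} if $gX=Y$ for
every solution $g$. We obtain matching sets by applying the same construction $F$
to $A$ and to $B$, provided that $F$ is \emph{equivariant}: $F(gA)=gF(A)$ for all
$g\in G$.

\paragraph{General Flow.}
Algorithm D (Section~\ref{sec:decide}) finds all solutions once it is given
nonempty matching sets of $O(n)$ frames. It works in any dimension.

Such sets need not exist. Two regular $n/2$-gons in orthogonal planes of $\R^4$
have at least $n^2/4$ rotational symmetries, and a frame has that many different
images under them. However, if we know the image of one plane, the problem again
reduces to Algorithm D (Section~\ref{sec:plane}).

Algorithm F (Section~\ref{sec:frames}) shows that one of these two situations can
always be reached. From two closest-pair graphs, it obtains either $O(n)$ frames
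or $O(1)$ planes. Together, these parts give the theorem.

\begin{theorem}[Kim and Rote \cite{KR}]\label{thm:main}
Congruence and direct congruence of two $n$-point sets in $\R^4$ are decidable by
a deterministic algorithm that takes $O(n\log n)$ time and $O(n)$ space.
\end{theorem}

\section{Deciding Congruence from Frames: Algorithm D}
\label{sec:decide}

We repeatedly ask all frames the same question, such as whether there is an input
point with coordinates $v$. If the answers differ, we discard at least half of
the frames. If all answers are positive, we discard the points that were found.

\medskip\noindent
\textbf{Algorithm D} (\emph{Prune frames and remove orbits}).
The input consists of sets $A,B\subset\R^d$ and matching sets of frames
$X,Y\subseteq G$ with $X\ne\emptyset$. All four sets have size $O(n)$. The output
is the list of all solutions.

\begin{itemize}
\item[\bf D1.] [Initialize.]
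If $|A|\ne|B|$ or $|X|\ne|Y|$, stop: there is no solution. Set $A':=A$ and
$B':=B$.

\item[\bf D2.] [Choose generators.]
Pick arbitrary frames $x_0\in X$ and $y_0\in Y$. Apply
Lemma~\ref{lem:generators} to $H:=x_0^{-1}X$, obtaining a set $S$.

\item[\bf D3.] [Test the generators.]
If $Xs\ne X$ or $Ys\ne Y$ for some $s\in S$, go to D6 with
\[
  X':=\{x\in X: xs\in X\},\qquad Y':=\{y\in Y: ys\in Y\}.
\]

\item[\bf D4.] [Finished?]
(Now $H=\gen S$, $X=x_0H$, and $Y=y_0H$.) If $A'=\emptyset$, return the list
$Yx_0^{-1}$.

\item[\bf D5.] [Test an orbit.]
Pick any $a\in A'$ and set $v:=x_0^{-1}a$. Compute the orbit $Hv$ by
breadth-first search from $v$ along the arcs $w\to sw$, $s\in S$. From it, form
the sets $Xv=x_0(Hv)$ and $Yv=y_0(Hv)$. If $Xv\subseteq A'$ and $Yv\subseteq B'$,
remove them from $A'$ and $B'$, respectively, and return to D4. Otherwise, go to
D6 with
\[
  X':=\{x\in X: xv\in A'\},\qquad Y':=\{y\in Y: yv\in B'\}.
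\]

\item[\bf D6.] [Prune.]
If $|X'|\ne|Y'|$, stop: there is no solution. Replace $(X,Y)$ by $(X',Y')$ if
$|X'|\le|X|/2$, and by $(X\setminus X',Y\setminus Y')$ otherwise. Return to D2.
\end{itemize}

\begin{lemma}\label{lem:decide}
Algorithm D lists all solutions in $O(n\log n)$ time and $O(n)$ space.
\end{lemma}

\begin{proof}
We have $|X|=|Y|$ at all times after D1. We first justify the assertion in D4. If
all tests in D3 are passed, then $Hs=H$ and $Ys=Y$ for all $s\in S$. Hence
$H=\gen S$ by Lemma~\ref{lem:generators}, and $y_0H\subseteq Y$. Since
$|H|=|Y|$, we get $Y=y_0H$. As $H$ is a finite group, each of its elements is a
product of elements of $S$. So the search in D5 finds the whole orbit.

\emph{Correctness.} The following two statements hold after D1, and we claim
that they remain true.
\begin{enumerate}
\item[(a)] Every solution $g$ satisfies $gX=Y$ and $gA'=B'$.
\item[(b)] For all $x\in X$ and $y\in Y$, the matrix $yx^{-1}$ maps
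  $A\setminus A'$ onto $B\setminus B'$.
\end{enumerate}
Let $g$ be a solution. It multiplies frames from the left, whereas $s$ and $v$
multiply them from the right. So (a) implies $g(Xv)=Yv$, and it implies $gX'=Y'$
for both definitions of $X'$ and $Y'$. Thus (a) is preserved, and a negative
answer in D1 or D6 is correct. Statement (b) is not harmed by shrinking $X$ and
$Y$. When an orbit is removed, we have $X=xH$ and $Y=yH$ for all $x\in X$ and
$y\in Y$. Hence $yx^{-1}(Xv)=Yv$, and (b) is preserved.

When $A'=\emptyset$, every element of $Yx_0^{-1}$ is a solution, by (b) and
$|A|=|B|$. Conversely, every solution $g$ has $gx_0\in Y$, by (a).

\emph{Running time.} On entry to D6, we have $x_0\in X'$ and $(X',Y')\ne(X,Y)$.
So if $|X'|=|Y'|$, then $X'$ is a nonempty proper subset of $X$. The new set $X$
is therefore nonempty and at most half as large as the old one.

Consider one round, which starts at D2 with $m=|X|$ frames. Steps D2, D3 and D6
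take $O(m\log n)$ time. The search and the containment tests in D5 take
$O(|Hv|\log n)$ time, because $|S|=O(1)$. If the orbit is removed, we charge this
to the $|Hv|$ points that leave $A'$ for good. These charges add up to
$O(n\log n)$ over all rounds. Otherwise the round ends, and this last execution
of D5 costs $O(m\log n)$, since $|Hv|\le m$. The values of $m$ decrease
geometrically, so their sum is $O(n)$. We store only a constant number of sets of
size $O(n)$.
\end{proof}

\section{When the Image of a Plane Is Known}
\label{sec:plane}

\begin{lemma}\label{lem:plane}
Let $A,B\subset\R^4\setminus\{0\}$ be $n$-point sets, and let $P$ and $Q$ be
planes through the origin. In $O(n\log n)$ time and $O(n)$ space, one can decide
whether some rotation takes both $A$ to $B$ and $P$ to~$Q$.
\end{lemma}

\begin{proof}
Write $\R^4=\CC^2$, and rotate $A$ and $B$ separately so that $P$ and $Q$ become
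$\CC\times\{0\}$. A rotation that preserves this plane also preserves
$\{0\}\times\CC$, and it keeps the orientation of both planes or reverses both.
So it has the form $(z,w)\mapsto(\alpha z,\beta w)$ or
$(z,w)\mapsto(\alpha\bar z,\beta\bar w)$, with $|\alpha|=|\beta|=1$. A second run
with the complex conjugate of $A$ takes care of the second form. It remains to
treat the group $G$ of all maps $\diag(\alpha,\beta)$.

Each point $(z,w)$ with $zw\ne0$ defines the frame $\diag(z/|z|,w/|w|)$, and this
construction is equivariant under $G$. If $A$ contains such a point, we collect
these frames for $A$ and for $B$ and call Algorithm D.

Otherwise $A=(A_1\times\{0\})\cup(\{0\}\times A_2)$, and there is no solution
unless $B$ has the same form. The conditions $\alpha A_1=B_1$ and $\beta A_2=B_2$
are then independent. Each of them is trivial if $A_i=\emptyset$. Otherwise
Algorithm D decides it, using the group $\SO(2)$ of unit complex numbers and the
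frames $z/|z|$ for $z\in A_i$ and for $z\in B_i$.
\end{proof}

\section{Constructing Frames: Algorithm F}
\label{sec:frames}

\noindent
\textbf{Algorithm F} (\emph{Test direct congruence in 4-space}).
Steps F1--F3 are described for $A$ and are carried out for $B$ as well. As soon
as two corresponding sets differ in size, we answer no.

\begin{itemize}
\item[\bf F1.] [Directions.]
Set $U:=\{\pm a/\|a\|: a\in A\}$. If $U=\{u,-u\}$, then $A$ lies on a line, and
$gA$ depends only on $gu$. In this case, try one rotation for each of the two
possible images of $u$, and stop.

\item[\bf F2.] [Two vectors.]
Compute the closest-pair graph of $U$. For each ordered pair $(u,u')$ of adjacent
vertices, let $(e_1,e_2)$ be its Gram--Schmidt orthonormalization. Let $E$ be the
set of these pairs, and let $\Pi$ be the set of planes that they span.

\item[\bf F3.] [Four vectors.]
Compute the closest-pair graph of $\Pi\subset\R^{16}$. For each pair
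$(e_1,e_2)\in E$, spanning a plane $P$, for each neighbor $Q$ of $P$, and for
$j=1,2$, compute
\[
  w:=(I-P)Qe_j .
\]
If $w\ne0$, complete $e_1,e_2,w/\|w\|$ to a frame in $\SO(4)$; the fourth vector
is unique. Let $X$ be the set of these frames.

\item[\bf F4.] [Frames found?]
If $X\ne\emptyset$, get the answer from Algorithm D with $G=\SO(4)$, where $Y$ is
the set of frames obtained from $B$.

\item[\bf F5.] [Few planes.]
Otherwise, fix one plane $P\in\Pi$. Apply Lemma~\ref{lem:plane} to $P$ and each
plane $Q$ obtained from $B$ in F2. Answer yes if one of these tests succeeds, and
no otherwise.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The sets $U$, $E$, $\Pi$ and $X$ are defined without arbitrary choices, by
operations that commute with rotations. In particular, replacing $e_j$, $P$, $Q$
by $ge_j$, $gPg^{-1}$, $gQg^{-1}$ turns $w$ into $gw$. So a solution maps each of
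the four sets onto its counterpart for $B$. If $|U|>2$, the smallest distance in
$U$ is less than $2$, so adjacent vectors are linearly independent. Thus F2 is
well defined, and $\Pi\ne\emptyset$. Correctness now follows from
Lemmas~\ref{lem:decide} and~\ref{lem:plane}.

Both closest-pair graphs have bounded degree. Hence all four sets have size
$O(n)$, and F1--F4 take $O(n\log n)$ time and $O(n)$ space. It remains to show
that $|\Pi|=O(1)$ when F5 is reached. Suppose that $|\Pi|\ge2$, and let $P,Q$ be a
closest pair in $\Pi$. Some pair of $E$ spans $P$, and it has produced no frame.
By Lemma~\ref{lem:subspaces}, $\|P-Q\|\ge\sqrt2$. So any two planes of $\Pi$ have
distance at least $\sqrt2$, while each has norm $\sqrt2$.
Lemma~\ref{lem:packing} with $p=0$ gives $|\Pi|\le3^{16}$.
\end{proof}

\section{Extension to Higher Dimensions}
\label{sec:higher}

Time $O(n\log n)$ has been conjectured to suffice in every fixed dimension, see
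\cite[Section~4]{KR}. We confirm this. In this section, reflections are allowed.

\begin{theorem}\label{thm:higher}
For every fixed $d$, congruence of two $n$-point sets in $\R^d$ is decidable by a
deterministic algorithm that takes $O(n\log n)$ time and $O(n)$ space.
\end{theorem}

We treat a more general problem. The coordinates are divided into \emph{blocks},
$\R^d=V_1\oplus\dots\oplus V_r$, and solutions must lie in
$G=\Orth(V_1)\times\dots\times\Orth(V_r)$. Initially $r=1$. The \emph{support} of
a point is the set of indices $i$ for which its component in $V_i$ is nonzero.
Let $A_J$ and $B_J$ consist of the points with support $J$. Since $G$ preserves
supports, we may assume $|A_J|=|B_J|$ for all $J$, and we consider only supports
that occur. An element $(g_1,\dots,g_r)\in G$ is a solution if and only if, for
each $J$, the tuple $(g_i)_{i\in J}$ belongs to
\[
  C_J:=\Bigl\{h\in\prod_{i\in J}\Orth(V_i) : hA_J=B_J\Bigr\}.
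\]
We first list each set $C_J$ and then combine the lists.

\subsection{Frames for One Support}

A \emph{partial frame} consists of an orthonormal sequence in each block $V_i$,
$i\in J$. Every point of $A_J$ gives a partial frame with one vector per block,
namely its normalized component. While the sequences in some block $V_i$ have
length $k<\dim V_i$, we imitate F3 in the first such block. Let $\Pi$ be the set
of subspaces spanned by these sequences. Consider a partial frame whose sequence
$e_1,\dots,e_k$ in $V_i$ spans $P$. We replace it by all its extensions by one
vector $w/\|w\|$, where $w=(I-P)Qe_j\ne0$, $1\le j\le k$, and $Q$ is a neighbor of
$P$ in the closest-pair graph of $\Pi$. We do the same for $B_J$, and we reject
the instance if corresponding sets differ in size.

There are fewer than $d$ such steps. Each is equivariant under $G$ and increases
the number of partial frames by at most a constant factor. If the set of partial
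frames never becomes empty, we end with matching sets of $O(n)$ frames in
$\prod_{i\in J}\Orth(V_i)$. Algorithm D then lists $C_J$, and $|C_J|=O(n)$.

Suppose that some step leaves no partial frame. By Lemma~\ref{lem:subspaces}, the
subspaces in $\Pi$ have pairwise distance at least $\sqrt2$. Their norms are at
most $\sqrt d$, so $|\Pi|=O(1)$ by comparing volumes. Fix $P\in\Pi$. A solution
must map $P$ to one of the $O(1)$ corresponding subspaces $Q$ for $B_J$. For each
$Q$, we apply orthogonal maps of $V_i$ to $A$ and to $B$ that turn $P$ and $Q$
into the same coordinate subspace. We split $V_i$ into this subspace and its
orthogonal complement, and we solve the new instance recursively. Since $r$
increases and cannot exceed $d$, only $O(1)$ instances arise.

\subsection{Combining the Supports}

The groups that occur now can be too large to be listed. We represent them by
generators.

\begin{lemma}\label{lem:reduce}
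Let $\Gamma$ be a direct product of $O(1)$ groups of orthogonal matrices, each of
order $O(n)$. Given a set $T\subseteq\Gamma$ of size $O(n)$, one can find $O(1)$
generators of $\gen T$ in $O(n\log n)$ time and $O(n)$ space.
\end{lemma}

\begin{proof}
We use induction on the number of factors; with no factors, there is nothing to
do. Let $\pi$ be the projection to the first factor. For a set $L\subseteq\Gamma$
of constant size, breadth-first search lists the group $K=\pi(\gen L)$, with one
preimage in $\gen L$ for each element, in $O(|K|\log n)$ time.

Start with $L=\emptyset$ and scan the elements $t\in T$. Whenever
$\pi(t)\notin K$, add $t$ to $L$ and list the enlarged group $K$. Then find
generators of $K$ by Lemma~\ref{lem:generators}, and replace $L$ by their listed
preimages. This replacement does not change $K$, and it keeps $L$ a subset of
$\gen T$ of constant size. Each enlargement at least doubles $|K|$, so the scan
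takes $O(n\log n)$ time.

List $K$ once more from the final set $L$. For each $t\in T$, look up
$\ell_t\in\gen L$ with $\pi(\ell_t)=\pi(t)$. Then $\gen T$ is generated by $L$
and $T'=\{\ell_t^{-1}t: t\in T\}$. The elements of $T'$ are trivial in the first
factor, so by induction we can replace $T'$ by $O(1)$ generators of $\gen{T'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:higher}]
By the previous subsection, we may assume that all sets $C_J$ are listed,
nonempty, and of size $O(n)$. Each is a left coset of the symmetry group of $A_J$
within $\prod_{i\in J}\Orth(V_i)$. We must decide whether one can select an
element from each $C_J$ so that the selected elements agree in all blocks that
they share.

For each index $i$ that occurs in a support, choose one such support $J$. The
$i$-th components of the elements of $C_J$ form a coset $\gamma_i\Gamma_i$ of a
group $\Gamma_i$ of order $O(n)$. Multiply the $i$-th components in all lists by
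$\gamma_i^{-1}$ from the left; this does not affect the answer. Now the common
$i$-th component must lie in $\Gamma_i$, so we intersect every $C_J$ with
$\prod_{i\in J}\Gamma_i$. If a list becomes empty, there is no solution.
Otherwise, all lists are still cosets.

The set $\prod_JC_J$ of all selections is a coset $cH$ in a product of $O(1)$
groups $\Gamma_i$, taken with repetitions. Applying Lemma~\ref{lem:generators} to
the group of each coset $C_J$ gives $O(1)$ generators of $H$. Agreement is
expressed by $O(1)$ equations. Each says that the components in two positions $p$
and $q$, which belong to the same group $\Gamma_i$, are equal. We impose the
equations one by one, and we maintain the remaining selections as a coset $cH$
with $O(1)$ generators for $H$.

To impose an equation, let $H$ act on $\Gamma_i$ by $h*z=h_pzh_q^{-1}$. The
selection $ch$ satisfies $c_ph_p=c_qh_q$ if and only if $h*I=z_0$, where
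$z_0=c_p^{-1}c_q$. By breadth-first search, list the orbit of $I$, which has
$O(n)$ elements. Record for each of its elements $z$ some $u_z\in H$ with
$u_z*I=z$, where $u_I$ is the identity. If $z_0$ is not in the orbit, there is no
solution. Otherwise, the remaining selections form the coset $cu_{z_0}H'$, where
$H'$ is the stabilizer of $I$. Schreier's lemma \cite[Lemma~4.2.1]{Ser} states
that $H'$ is generated by the elements $u_{s*z}^{-1}\,s\,u_z$, where $z$ ranges
over the orbit and $s$ over the generators of $H$. Lemma~\ref{lem:reduce} reduces
these $O(n)$ generators to $O(1)$.

Each equation thus takes $O(n\log n)$ time and $O(n)$ space. A solution exists
exactly if all equations can be imposed.
\end{proof}

\section{Concluding Remarks}

\paragraph{Implementability.}
Constants such as $3^{16}$ come from the simplest volume argument, and we have
made no attempt to improve them. Like the algorithm of Kim and Rote, ours relies
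on exact equality tests. We make no claim about its behavior under rounding.

\paragraph{Dependence on the dimension.}
If $d$ is part of the input, congruence testing is at least as hard as graph
isomorphism~\cite{Aku}. The constant in Theorem~\ref{thm:higher} grows quickly
with $d$. How small can it be made while the dependence on $n$ remains
$n\log n$?

\end{document}
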